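# Langmuir instability of periodic water waves of arbitrary amplitude

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study three-dimensional perturbations of symmetric periodic gravity waves that travel without stagnation over a current of finite depth. Neither the amplitude nor the vorticity is assumed to be small. Suppose that the vorticity has, at some point, the sign of a wind-driven current. Then, for every spanwise wave number, the linearized free-surface Euler equations have infinitely many smooth growing modes with real growth rates. The number of these modes obeys a Weyl law, whose constant is explicit and is positive precisely under this sign condition. For small waves the growth rates are of first order in the amplitude, and after scaling they converge to the eigenvalues of a Craik–Leibovich problem for Langmuir circulation. The proof uses a self-adjoint formulation of the growing-mode problem and a positivity property of the particle drift that holds at every amplitude.

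## 1. Introduction

An inviscid incompressible liquid of unit density lies between the flat bed $y=0$ and a free surface $y=\eta(t,x,z)$. Its velocity $\mathbf u=(u_1,u_2,u_3)$ and pressure $P$ obey

$$\partial_t\mathbf u+\mathbf u\cdot\nabla\mathbf u=-\nabla(P+gy),\qquad \nabla\cdot\mathbf u=0, \tag{1.1}$$

where $g>0$, with the boundary conditions

$$\eta_t+u_1\eta_x+u_3\eta_z=u_2,\quad P=P_{\rm atm}\quad\text{on } y=\eta,\qquad u_2=0\quad\text{on }y=0. \tag{1.2}$$

Periodic waves that are independent of $z$ and travel in the positive $x$-direction exist for general distributions of the vorticity $\omega=\partial_xu_2-\partial_yu_1$. Constantin and Strauss [CS1] constructed global continua of them. A wind blowing along the waves drives a current that increases toward the surface, which corresponds to $\omega<0$. This paper concerns the stability of such waves.

For small irrotational waves much is known. The Benjamin–Feir instability was established in [BM, NS, BMV], high-frequency instabilities in [BCMV], and transverse instabilities in [CNS, BMR].

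Less is known in the presence of vorticity. Constantin and Strauss [CS2] studied formal stability. Hur and Lin [HL] proved that small waves inherit the instability of an unstable shear flow. They also suggested that small waves with a monotone vorticity function are stable to plane perturbations. Plane modulations of small waves with constant vorticity were treated recently in [HHY, CN, FS], and vorticity can suppress the Benjamin–Feir instability. At large amplitude, Leblanc [Le] showed by geometric optics that the explicit waves of Gerstner are unstable when they are steep.

In the sea, waves on a wind-driven current are accompanied by rolls whose axes point along the direction of propagation. These were described by Langmuir [La]. Working with the averaged equations of Craik and Leibovich [CL], Craik [C1] and Leibovich [Lb] explained the rolls as an instability, which occurs when the current and the Stokes drift are sheared in the same sense. The theory was extended to strong currents in [C2, PW, Ph]. All of these analyses are formal expansions in the wave amplitude. We know of no published proof that the predicted growing modes exist for (1.1)–(1.2), even for small waves.

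**The main results.** We prove that these modes exist at every amplitude. Work in the frame of the wave, where the velocity is $\mathbf u_e$, and label each streamline by its mean height $Y\in[0,h]$. Let $V(Y)$ be the mean horizontal velocity of a particle on the streamline, and let $\langle\cdot\rangle$ denote the time average along it. We call

$$S(Y)=V'(Y)+\omega(Y)V(Y)^2\big\langle|\mathbf u_e|^{-2}\big\rangle \tag{1.3}$$

the *drift shear*. It vanishes for a parallel flow, and for an irrotational wave it is the gradient of the Stokes drift. We show that $S>0$ above the bed for every symmetric wave without stagnation, whatever its amplitude and vorticity (Proposition 2.3).

Fix any spanwise wave number $\ell>0$, and consider perturbations having the period of the wave in $x$. Let $N(\lambda)$ be the number of independent growing modes with real growth rate greater than $\lambda$. Our main result (Theorem 4.1) is that all sufficiently small unstable eigenvalues are real, and that

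$$\lim_{\lambda\to0+}\lambda N(\lambda)=\frac{\ell}{\pi}\int_0^h\sqrt{\omega_-S}\;dY,\qquad \omega_-=\max(-\omega,0). \tag{1.4}$$

Hence *a wave whose vorticity is negative at a single point has infinitely many growing modes at every spanwise wavelength*. The underlying current may be perfectly stable. The product $\omega S$ plays the part of the squared buoyancy frequency of a stratified fluid. This analogy, familiar from the averaged theory [Lb], is therefore exact for the slowly growing modes at any amplitude.

We also estimate the growth rates. Vorticity of size $\delta$, added to a Stokes wave of any amplitude, produces growth rates at least of order $\sqrt\delta$ (Corollary 4.5). For a wave of small amplitude $\varepsilon$ on a current of strength $\delta$, the rates are asymptotic to $\varepsilon\sqrt\delta\,\Lambda_j$, where the $\Lambda_j$ are the eigenvalues of an explicit system of ordinary differential equations (Theorem 5.1). On a fixed current they are of order $\varepsilon$, whereas Benjamin–Feir rates are of order $\varepsilon^2$.

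All results concern the linearized equations. When $\omega\ge0$ everywhere, (1.4) says that $N(\lambda)=o(1/\lambda)$, and we do not assert stability.

**Ideas of the proofs.** As in [HL], we use the action-angle variables of the steady flow. Writing the perturbation in isovortical form [AK] and composing with the reflection $R$ about the crest turns the growing-mode problem into

$$(R+K(\lambda))\mathbf w=0.$$

Here $K(\lambda)$ is compact, and it is self-adjoint for real $\lambda$. The operator is strongly indefinite, but all except finitely many negative directions of $R$ can be eliminated at once for all $\lambda>0$. What remains has a finite Morse index, and each change of the index produces a growing mode. Continuation of this kind follows Lin [Li].

As $\lambda\to0$, the index is governed by the Schrödinger operator $-\lambda^2\ell^{-2}\partial_Y^2+\omega S$. To count the modes exactly, we show that all but finitely many crossings have the same direction. For this we use the energy on even perturbations as an indefinite inner product, in the spirit of [LZ].

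The positivity of $S$ comes from a Cauchy–Riemann relation between the pressure and the flow angle. The elliptic equation for the angle was used by Hamel and Nadirashvili [HN], and its link with the pressure by Gui, Li, Xie and Xu [GLXX].

Section 2 treats the steady waves and Section 3 the linearized problem. The main theorem is proved in Section 4. Section 5 is devoted to small waves.

## 2. Periodic traveling waves and their drift

**Definition 2.1.** A *periodic wave* is a solution of (1.1)–(1.2) that is independent of $z$, is steady in a frame moving in the positive $x$-direction, and has the following properties in that frame.

1. The surface $\eta_e$, the velocity $\mathbf u_e=(u_e,v_e,0)$ and the pressure $P_e$ are $2\pi/\alpha$-periodic in $x$ and smooth up to the boundary.
2. There is no stagnation: $u_e<0$ in the closed fluid region.
3. The functions $\eta_e,u_e,P_e$ are even in $x$, and $v_e$ is odd.
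4. The function $\eta_e$ is not constant.

All nontrivial waves in [CS1] with a smooth vorticity function are of this kind. The symmetry is automatic if the profile is monotone between crests and troughs [CEW].

### 2.1. Action-angle variables

Each streamline is a graph. Let $Y\in[0,h]$ be its mean height, and let $2\pi/(\alpha|V(Y)|)$, with $V<0$, be the time a particle takes to cross one period. Put $X=V(Y)t$, where $t$ is the travel time from the line $x=0$.

The stream function, defined by $d\psi=u_e\,dy-v_e\,dx$, satisfies $dx\wedge dy=dt\wedge d\psi$ and $d\psi=V\,dY$. Hence $(x,y)=\mathbf r(X,Y)$ is a smooth area-preserving change of variables, and

$$\mathbf u_e=V(Y)\,\mathbf r_X,\qquad \omega=\omega(Y).$$

One period of the fluid corresponds to $D=(\mathbb R/\tfrac{2\pi}{\alpha}\mathbb Z)\times(0,h)$, and the surface to $\Gamma=\{Y=h\}$. Set

$$\rho=|\mathbf r_X|,\qquad \beta=\rho^{-2}\,\mathbf r_X\cdot\mathbf r_Y,\qquad g_e(X)=-\partial_YP_e(X,h).$$

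Then $\rho$ and $g_e$ are even in $X$, $\beta$ is odd, and

$$|u\,\mathbf r_X+v\,\mathbf r_Y|^2=\rho^2(u+\beta v)^2+\rho^{-2}v^2. \tag{2.1}$$

We write $\langle\phi\rangle$ for the mean of $\phi$ in $X$, and put

$$\phi^\circ=\phi-\langle\phi\rangle,\qquad \check\phi(X,Y)=\phi(-X,Y).$$

Integrals in $X$ are normalized, so that $\int_D\phi=\int_0^h\langle\phi\rangle\,dY$ and $\int_\Gamma\phi=\langle\phi(\cdot,h)\rangle$. An unmarked integral is over $0<Y<h$, and a prime denotes $d/dY$. In this notation (1.3) reads

$$S=V'+\omega\langle\rho^{-2}\rangle .$$

### 2.2. Positivity of the drift shear

Let $\vartheta\in(-\pi/2,\pi/2)$ be the inclination of the streamlines, so that $\mathbf r_X=\rho(\cos\vartheta,\sin\vartheta)$.

**Lemma 2.2.** *We have $S=2V\langle\rho^{-2}\vartheta_X\rangle$.*

*Proof.* Since the Jacobian is one,

$$\mathbf r_Y=\beta\rho(\cos\vartheta,\sin\vartheta)+\rho^{-1}(-\sin\vartheta,\cos\vartheta).$$

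The tangential component of $\mathbf r_{XY}=\mathbf r_{YX}$ gives $\rho_Y=(\beta\rho)_X-\rho^{-1}\vartheta_X$. The velocity one-form is $V\rho^2(dX+\beta\,dY)$, so

$$\omega=(V\beta\rho^2)_X-(V\rho^2)_Y=-V\rho^2\beta_X-V'\rho^2+2V\vartheta_X .$$

Divide by $\rho^2$ and take the mean. ∎

**Proposition 2.3.** *For every periodic wave, $S(Y)>0$ for $0<Y\le h$.*

*Proof.* Let $q=|\mathbf u_e|=|V|\rho$ and $\Pi=P_e+gy$. From $q^2\nabla\vartheta=u_e\nabla v_e-v_e\nabla u_e$ and the steady equations we get

$$q^2\vartheta_x=-\Pi_y,\qquad q^2\vartheta_y=\Pi_x .$$

Since $\mathbf r$ preserves area, it follows that

$$\nabla\cdot(q^{-2}\nabla\Pi)=0,\qquad \Pi_X\vartheta_Y-\Pi_Y\vartheta_X=q^{-2}|\nabla\Pi|^2. \tag{2.2}$$

Fix $Y_0\in(0,h]$. By Bernoulli's law, $q^2=2(B_0-\Pi)$ on this streamline for some constant $B_0$. So there is a smooth function $\Theta$ on $\mathbb R$, with positive derivative $\dot\Theta$, such that $q^{-2}=\Theta(\Pi)$ on $Y=Y_0$. By (2.2),

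$$\frac{d}{dY}\langle\Theta(\Pi)\vartheta_X\rangle=-\big\langle\dot\Theta(\Pi)\,q^{-2}|\nabla\Pi|^2\big\rangle .$$

As $\vartheta=0$ on the bed, Lemma 2.2 yields

$$S(Y_0)=2|V(Y_0)|^3\int_0^{Y_0}\big\langle\dot\Theta(\Pi)\,q^{-2}|\nabla\Pi|^2\big\rangle\,dY\ge0 .$$

If $S(Y_0)=0$, then $\Pi$ is constant on an open set. By unique continuation [Ar] for the elliptic equation in (2.2), it is constant everywhere. But $\Pi=P_{\rm atm}+g\eta_e$ on the surface, and $\eta_e$ is not constant. ∎

## 3. Linearization of the three-dimensional problem

A periodic wave and a number $\ell>0$ are now fixed.

### 3.1. The growing-mode problem

The perturbations $\mathbf w,p,\eta$ of the velocity, pressure and surface satisfy

$$\begin{aligned}
&\partial_t\mathbf w+\mathbf u_e\cdot\nabla\mathbf w+\mathbf w\cdot\nabla\mathbf u_e+\nabla p=0,\qquad\nabla\cdot\mathbf w=0,\\
&\eta_t+\partial_x\big(u_e(x,\eta_e)\eta\big)=\mathbf w\cdot(-\partial_x\eta_e,1,0),\qquad p+\eta\,\partial_yP_e=0\quad\text{on }y=\eta_e,
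\end{aligned} \tag{3.1}$$

and $\mathbf w$ is tangent to the bed. A *mode* with *eigenvalue* $\lambda$ is a nonzero smooth solution, $2\pi/\alpha$-periodic in $x$, whose velocity, pressure and surface have the form

$$e^{\lambda t}\big((u\,\mathbf r_X+v\,\mathbf r_Y)\cos\ell z+w\sin\ell z\;\mathbf e_z\big),\qquad e^{\lambda t}p\cos\ell z,\qquad e^{\lambda t}\eta\cos\ell z .$$

It is a *growing mode* if $\operatorname{Re}\lambda>0$. From now on $\mathbf w$ denotes the triple $(u,v,w)$ of functions on $D$. Put

$$T=\lambda+V\partial_X,\qquad \zeta=x_X(\cdot,h)\,\eta,$$

and let $u^\flat$ and $v^\flat$ be the scalar products of $u\mathbf r_X+v\mathbf r_Y$ with $\mathbf r_X$ and $\mathbf r_Y$.

Regarded as a one-form, the convective term in (3.1) is the Lie derivative of the perturbation along $V\partial_X$, plus the contraction of the perturbation with $\omega\,dX\wedge dY$. Thus (3.1) becomes

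$$\begin{aligned}
&Tu^\flat-\omega v+p_X=0,\qquad Tv^\flat+V'u^\flat+\omega u+p_Y=0,\qquad Tw-\ell p=0,\\
&T\zeta-v=0,\qquad p=g_e\zeta\qquad\text{on }\Gamma,
\end{aligned} \tag{3.2}$$

with $\mathbf w$ in the space

$$\mathcal H=\{\mathbf w\in L^2(D)^3:\ u_X+v_Y+\ell w=0,\ \ v(\cdot,0)=0\}.$$

We give $\mathcal H$ the inner product

$$(\mathbf w_1,\mathbf w_2)=\int_D(u_1^\flat u_2+v_1^\flat v_2+w_1w_2).$$

The space is real. For complex $\lambda$, all forms are extended bilinearly to its complexification. The trace of $v$ on $\Gamma$ belongs to $H^{-1/2}(\Gamma)$, and

$$\int_D(\chi_Xu+\chi_Yv-\ell\chi w)=\int_\Gamma\chi v\qquad\text{for }\chi\in H^1(D). \tag{3.3}$$

The reflection

$$R(u,v,w)=(-\check u,\check v,\check w)$$

is an orthogonal involution of $\mathcal H$. We denote its eigenspaces by $\mathcal H_\pm$.

### 3.2. Reduction to an operator equation

Let $\lambda_*=\alpha\min|V|$, and consider the connected open set

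$$\mathcal O=\{\operatorname{Re}\lambda\ne0\}\cup\{0<|\lambda|<\lambda_*\}.$$

On the $n$-th Fourier component in $X$, the operator $T$ is multiplication by $\lambda+in\alpha V(Y)$. So for $\lambda\in\mathcal O$, both $T^{-1}$ and $\partial_XT^{-1}$ are bounded on each $H^k(D)$ and holomorphic in $\lambda$. On functions of zero mean they are holomorphic in the whole disc $|\lambda|<\lambda_*$.

To $\mathbf w\in\mathcal H$ we associate the particle displacements across and along the streamlines,

$$b=T^{-1}v,\qquad A=T^{-1}(u+V'b).$$

We also use the seminorm

$$[\mathbf w]=\|\partial_X^{-1}v^\circ\|_{L^2(D)}+\|\partial_X^{-1}v^\circ\|_{L^2(\Gamma)}.$$

**Lemma 3.1.**

*(a) For $\lambda\in\mathcal O$, the map $\mathbf w\mapsto b$ is bounded from $\mathcal H\cap H^k(D)^3$ to $H^{k+1}(D)$. The same holds for $\mathbf w\mapsto b^\circ$ when $|\lambda|<\lambda_*$.*

*(b) For $\lambda\ge0$ we have $\|b^\circ\|_{L^2(D)}+\|b^\circ\|_{L^2(\Gamma)}\le C[\mathbf w]$, with $C$ independent of $\lambda$.*

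*(c) For each $\tau>0$ there is a closed subspace $\mathcal H^\tau\subset\mathcal H$ of finite codimension on which*

$$[\mathbf w]+\|\langle\beta v\rangle\|_{L^2(0,h)}\le\tau\|\mathbf w\|.$$

*Proof.* Part (a) follows from $b_X=\partial_XT^{-1}v$ and $b_Y=-T^{-1}(u_X+\ell w+V'b_X)$. Part (b) follows from $|\lambda+in\alpha V|\ge|n|\lambda_*$.

For (c), note that $\mathbf w\mapsto\partial_X^{-1}v^\circ$ is bounded into $H^1(D)$. Also $\mathbf w\mapsto\langle\beta v\rangle$ is bounded into $H^1(0,h)$, because

$$\langle\beta v\rangle'=\langle\beta_Yv+\beta_Xu-\ell\beta w\rangle.$$

The three maps in question are therefore compact, and a compact operator has arbitrarily small norm on a suitable closed subspace of finite codimension. ∎

For $\lambda\in\mathcal O$, define the symmetric form

$$\mathcal F_\lambda(\mathbf w_1,\mathbf w_2)=(\mathbf w_1,R\mathbf w_2)+\int_D\omega\big(u_1\check b_2+b_1\check u_2+V'b_1\check b_2\big)+\int_\Gamma g_eb_1\check b_2 . \tag{3.4}$$

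Let $F(\lambda)=R+K(\lambda)$ be the operator on $\mathcal H$ that represents it. We abbreviate $\mathcal F_\lambda(\mathbf w,\mathbf w)$ to $\mathcal F_\lambda(\mathbf w)$.

**Proposition 3.2.**

*(a) The operator $K(\lambda)$ is compact and holomorphic in $\mathcal O$. It is self-adjoint for real $\lambda$, and tends to zero in norm as $\lambda\to+\infty$.*

*(b) For $\lambda\in\mathcal O$, the nonzero elements of $\ker F(\lambda)$ are exactly the velocities of the modes with eigenvalue $\lambda$. The eigenvalues form a discrete subset of $\mathcal O$.*

*(c) Away from the eigenvalues there is a holomorphic family of bounded operators*

$$\mathcal R(\lambda):\mathcal H\times H^{-1/2}(\Gamma)\to\mathcal H\times H^{1/2}(\Gamma)$$

*with the following property. If a smooth $(\mathbf w,p,\zeta)$ with $\mathbf w\in\mathcal H$ solves (3.2) with $u_0^\flat,v_0^\flat,w_0,\zeta_0$ on the right of the first four equations, where $\mathbf w_0\in\mathcal H$, then $(\mathbf w,\zeta)=\mathcal R(\lambda)(\mathbf w_0,\zeta_0)$.*

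*Proof.* (a) By Lemma 3.1(a), the maps $\mathbf w\mapsto b\in L^2(D)$ and $\mathbf w\mapsto b\in L^2(\Gamma)$ are compact. For $\lambda\ge1$ their norms are $O(\lambda^{-1})$ and $O(\lambda^{-1/2})$, respectively. Every term of $K$ contains one of these maps.

(b) Put $\chi=-T^{-1}p$. Since $T\chi_Y=(T\chi)_Y-V'\chi_X$, the system (3.2) is equivalent to

$$u^\flat=\omega b+\chi_X,\qquad v^\flat=-\omega A+\chi_Y,\qquad w=-\ell\chi,\qquad T\chi=-g_eb\ \text{ on }\Gamma, \tag{3.5}$$

together with $\zeta=b|_\Gamma$. Pair (3.5) with $R\mathbf w_2$, and use (3.3) and the identity

$$\langle(T^{-1}\phi_1)\,\check\phi_2\rangle=\langle\phi_1\,(T^{-1}\phi_2)^{\vee}\rangle. \tag{3.6}$$

The result is $\mathcal F_\lambda(\mathbf w,\mathbf w_2)=0$.

Conversely, let $F(\lambda)\mathbf w=0$ and set $\chi=-w/\ell$. Test with fields whose first two components are smooth and vanish near the bed, the third being fixed by the constraint. This shows that $\chi\in H^1(D)$ and that (3.5) holds.

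To prove smoothness, suppose that $\mathbf w\in H^k$. Then $b\in H^{k+1}$ and $A_X\in H^k$. The plane field $u\mathbf r_X+v\mathbf r_Y$ has divergence $-\ell w\in H^k$ and curl $-\omega A_X-(\omega b)_Y\in H^k$. Its normal component vanishes on the bed. On $\Gamma$ its tangential component is given by

$$u^\flat=\omega b-\partial_XT^{-1}(g_eb)\in H^{k+1/2}(\Gamma).$$

Elliptic regularity for the div-curl system gives $u,v\in H^{k+1}$, and (3.5) gives $w\in H^{k+1}$. By induction $\mathbf w$ is smooth. Discreteness follows from (a) and the analytic Fredholm theorem.

(c) In the inhomogeneous problem, the first three right-hand sides in (3.5) acquire the extra terms

$$\phi_1=T^{-1}u_0^\flat,\qquad\phi_2=T^{-1}(v_0^\flat-V'\phi_1),\qquad\phi_3=T^{-1}w_0 .$$

On $\Gamma$ we have $\zeta=b+T^{-1}\zeta_0$ and $T\chi=-g_e\zeta$. Hence

$$\mathcal F_\lambda(\mathbf w,\mathbf w_2)=\int_D(-\phi_1\check u_2+\phi_2\check v_2+\phi_3\check w_2)-\int_\Gamma g_e(T^{-1}\zeta_0)\,\check b_2 .$$

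The right side is bounded by $C(\|\mathbf w_0\|+\|\zeta_0\|_{H^{-1/2}})\|\mathbf w_2\|$. It remains to apply $F(\lambda)^{-1}$. ∎

It is useful to separate the mean displacement

$$f=\langle b\rangle=\langle v\rangle/\lambda .$$

It lies in $H^1(0,h)$, and satisfies $f(0)=0$ and $\lambda f'=-\ell\langle w\rangle$. From (3.4),

$$\mathcal F_\lambda(\mathbf w)=(\mathbf w,R\mathbf w)+\int\omega\big(2\langle u\rangle f+V'f^2\big)+\langle g_e\rangle f(h)^2+2f(h)\int_\Gamma g_eb^\circ+\mathcal K_\lambda(\mathbf w), \tag{3.7}$$

where

$$\mathcal K_\lambda(\mathbf w)=\int_D\omega(2u+V'b^\circ)\check b^\circ+\int_\Gamma g_eb^\circ\check b^\circ .$$

By Lemma 3.1(b),

$$|\mathcal K_\lambda(\mathbf w)|\le C\|\mathbf w\|\,[\mathbf w]\qquad\text{uniformly for }\lambda>0. \tag{3.8}$$

### 3.3. The energy of the modes

We regard a mode as the collection $s=(\mathbf w,b,A,\chi)$. For linear combinations of modes, define the energy and the symplectic form by

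$$\begin{aligned}
\mathcal E(s_1,s_2)&=(\mathbf w_1,\mathbf w_2)-\int_D\omega\big(Vb_1A_{2X}+Vb_2A_{1X}-V'b_1b_2\big)\\
&\qquad+\int_\Gamma\big(Vb_1\chi_{2X}+Vb_2\chi_{1X}+g_eb_1b_2\big),\\
\mathcal J(s_1,s_2)&=\int_D\omega(b_1A_2-A_1b_2)+\int_\Gamma(\chi_1b_2-b_1\chi_2).
\end{aligned}$$

If $s$ is a mode with eigenvalue $\lambda$, then by (3.5)

$$s^R=(R\mathbf w,-\check b,\check A,\check\chi)$$

is a mode with eigenvalue $-\lambda$.

**Lemma 3.3.** *Let $s_1,s_2$ be modes with eigenvalues $\lambda_1,\lambda_2\in\mathcal O$. Then $\mathcal E(s_1,s_2)=0$ unless $\lambda_1+\lambda_2=0$. If $s$ is a mode with eigenvalue $\lambda\in\mathcal O$, then*

$$\mathcal E(s+s^R,s+s^R)=2\lambda\,(\partial_\lambda\mathcal F_\lambda)(\mathbf w). \tag{3.9}$$

*Proof.* By (3.3) and (3.5),

$$(\mathbf w_1,\mathbf w_2)=\int_D\omega(b_1u_2-A_1v_2)+\int_\Gamma\chi_1v_2 .$$

Substitute $v_2=\lambda_2b_2+Vb_{2X}$ and $u_2=\lambda_2A_2+VA_{2X}-V'b_2$. Integrate by parts in $X$, and use $V\chi_{2X}+g_eb_2=-\lambda_2\chi_2$ on $\Gamma$. This gives

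$$\mathcal E(s_1,s_2)=\lambda_2\,\mathcal J(s_1,s_2).$$

Since $\mathcal E$ is symmetric and $\mathcal J$ is antisymmetric, the first assertion follows.

The left side of (3.9) is therefore $-2\lambda\mathcal J(s,s^R)$. For fixed $\mathbf w$ we have $\partial_\lambda b=-T^{-1}b$, so (3.6) gives

$$(\partial_\lambda\mathcal F_\lambda)(\mathbf w)=-2\int_D\omega A\check b+2\int_\Gamma\chi\check b=-\mathcal J(s,s^R).\qquad∎$$

## 4. Linear instability of waves of arbitrary amplitude

### 4.1. The main theorem and examples

For $\lambda>0$, let $N(\lambda)$ be the sum of $\dim\ker F(\lambda')$ over all real $\lambda'>\lambda$. By Proposition 3.2 this number is finite, and it counts the independent growing modes with real eigenvalue greater than $\lambda$.

**Theorem 4.1 (Langmuir instability).** *Consider any periodic wave in the sense of Definition 2.1, and any $\ell>0$.*

*(i) There is $\lambda_0>0$ such that every growing mode with $|\lambda|<\lambda_0$ has a real eigenvalue.*

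*(ii) We have*

$$\lim_{\lambda\to0+}\lambda N(\lambda)=\frac\ell\pi\int_0^h\sqrt{\omega_-S}\;dY .$$

*(iii) This limit is positive if and only if $\omega<0$ somewhere in the fluid. In that case there are infinitely many smooth growing modes, with real eigenvalues $\lambda_1\ge\lambda_2\ge\dots>0$ satisfying*

$$\lambda_j\sim\frac{\ell}{\pi j}\int_0^h\sqrt{\omega_-S}\;dY\qquad\text{as }j\to\infty .$$

**Remark 4.2 (Examples).**

(1) If the vorticity function is smooth and negative somewhere, then every nontrivial wave on the global continuum of [CS1] is unstable, however close it is to stagnation. This includes every negative constant vorticity. In particular it includes the strong negative vorticities for which small waves are stable to plane modulations [FS].

(2) A current $U(y)$ with $U'>0$ and $U''<0$ has no growing modes, by Yih's criterion [Y] and Squire's transformation. The small waves that bifurcate from it have a monotone vorticity function, and so belong to the class whose stability to plane perturbations was anticipated in [HL, Section 3.3]. In three dimensions all of them are unstable.

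### 4.2. Growing modes with small eigenvalues

**Lemma 4.3.** *There is $\lambda_0>0$ such that, if $\operatorname{Re}\lambda>0$, $|\lambda|<\lambda_0$ and $\ker F(\lambda)\ne0$, then $\lambda$ is real and $\partial_\lambda\mathcal F_\lambda$ is positive definite on $\ker F(\lambda)$.*

*Proof.* Choose $\nu\in(0,\lambda_*)$ so that the circle $|\lambda|=\nu$ contains no eigenvalue. Put $\mathcal X=\mathcal H\times H^{-1/2}(\Gamma)$.

*Step 1: a uniform estimate for combinations of modes.* Let $s=\sum c_is_i$ be a finite combination of modes with eigenvalues $0<|\lambda_i|<\nu$. Write $\mathbf s=(\mathbf w,b|_\Gamma)\in\mathcal X$ for its velocity and surface components. By Proposition 3.2(c),

$$\mathcal R(\lambda)\mathbf s=\sum_i\frac{c_i\,\mathbf s_i}{\lambda-\lambda_i}\qquad\text{for }|\lambda|=\nu. \tag{4.1}$$

For a single mode with eigenvalue $\lambda$ we have

$$b^\circ=T^{-1}v^\circ,\qquad A_X=\partial_XT^{-1}(u^\circ+V'b^\circ),\qquad\chi_X|_\Gamma=-\partial_XT^{-1}(g_e\zeta)^\circ .$$

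These formulas define a bounded operator

$$M(\lambda):\mathcal H\times H^{1/2}(\Gamma)\to H^1(D)\times L^2(D)\times L^2(\Gamma),$$

which is holomorphic in the full disc $|\lambda|<\lambda_*$. By (4.1) and Cauchy's formula, the combination $s$ satisfies

$$(b^\circ,A_X,\chi_X|_\Gamma)=\frac1{2\pi i}\oint_{|\lambda|=\nu}M(\lambda)\mathcal R(\lambda)\,\mathbf s\;d\lambda .$$

The right side is a fixed bounded operator applied to $\mathbf s\in\mathcal X$. Therefore

$$\|b^\circ\|_{H^1(D)}+\|A_X\|_{L^2(D)}+\|\chi_X\|_{L^2(\Gamma)}\le C\|\mathbf s\|_{\mathcal X}.$$

Moreover, there is a compact operator $\mathcal C:\mathcal X\to L^2(D)\times L^2(\Gamma)$ with $(b^\circ,b^\circ|_\Gamma)=\mathcal C\mathbf s$. Neither $C$ nor $\mathcal C$ depends on the combination.

*Step 2: the energy has finite index on even combinations.* Suppose now that $s=\sum c_i(s_i+s_i^R)$. Then $b$ is odd in $X$, so $b=b^\circ$. Every term of $\mathcal E(s,\bar s)-\|\mathbf w\|^2$ contains a factor $b$ or $\bar b$, and $\|\mathbf s\|_{\mathcal X}^2-\|\mathbf w\|^2\le C\|b\|_{L^2(\Gamma)}^2$. Step 1 gives

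$$\mathcal E(s,\bar s)\ge\|\mathbf s\|_{\mathcal X}^2-C\|\mathbf s\|_{\mathcal X}\|\mathcal C\mathbf s\| .$$

The right side is at least $\frac12\|\mathbf s\|_{\mathcal X}^2$ on a fixed subspace of $\mathcal X$ of finite codimension $d_0$. Also, $\mathbf s=0$ implies $s=0$ by (4.1). So any space of even combinations on which $\mathcal E(s,\bar s)\le0$ has dimension at most $d_0$.

*Step 3: counting exceptions.* Call an eigenvalue with $|\lambda|<\nu$, $\operatorname{Re}\lambda>0$ and $\operatorname{Im}\lambda\ge0$ *exceptional* in either of two cases:

- it is not real;
- it is real and has a real mode with $(\partial_\lambda\mathcal F_\lambda)(\mathbf w)\le0$.

For each exceptional $\lambda_i$, choose a mode $s_i$ (such a real mode in the second case), and put $e_i=s_i+s_i^R$.

The $e_i$ are linearly independent, by (4.1). By Lemma 3.3, $\mathcal E(e_i,\bar e_j)=0$ unless $\lambda_i=\pm\bar\lambda_j$, which happens only if $i=j$ and $\lambda_i$ is real. In that case $\mathcal E(e_i,\bar e_i)\le0$ by (3.9). Thus the energy is nonpositive on the span of the $e_i$, and by Step 2 there are at most $d_0$ exceptional eigenvalues.

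The set of eigenvalues is invariant under complex conjugation, so the lemma follows. ∎

### 4.3. Proof of Theorem 4.1

Let $E\subset\mathcal H_-$ be a closed subspace, of finite codimension $d$ in $\mathcal H_-$, such that

$$\mathcal F_\lambda(\mathbf e)\le-\tfrac12\|\mathbf e\|^2\qquad\text{for all }\mathbf e\in E\text{ and }\lambda>0. \tag{4.2}$$

On $\mathcal H_-$ the function $v$ is odd, so $f=0$. Hence, by (3.7) and (3.8), $E=\mathcal H_-\cap\mathcal H^\tau$ has this property when $\tau$ is small.

For $\mathbf w\in E^\perp$ and $\lambda>0$, define

$$\mathcal G_\lambda(\mathbf w)=\max_{\mathbf e\in E}\mathcal F_\lambda(\mathbf w+\mathbf e).$$

Let $m(\lambda)$ be the Morse index of this quadratic form, that is, the largest dimension of a subspace on which it is negative definite.

**Lemma 4.4.** *The index $m(\lambda)$ is finite. If $\lambda>0$ is not an eigenvalue, then $N(\lambda)\ge m(\lambda)-d$. Moreover, $N(\lambda)-m(\lambda)$ is constant for all sufficiently small such $\lambda$.*

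*Proof.* The form $\mathcal G_\lambda$ is represented by the Schur complement $G(\lambda)$ of $F(\lambda)$ with respect to $E$. This operator is self-adjoint and analytic in $\lambda$, and it differs from $R|_{E^\perp}$ by a compact operator. Since $R=I$ on $E^\perp$ apart from a space of dimension $d$, the operator $G(\lambda)-I$ is compact. So $m(\lambda)$ is finite. For large $\lambda$ we have $m(\lambda)=d$, because $K(\lambda)\to0$.

Adding the maximizing $\mathbf e$ maps $\ker G(\lambda)$ isomorphically onto $\ker F(\lambda)$. Under this map, $\partial_\lambda\mathcal G_\lambda$ corresponds to $\partial_\lambda\mathcal F_\lambda$.

By the perturbation theory of isolated eigenvalues [K], $m$ is constant between consecutive eigenvalues of the growing-mode problem. As $\lambda$ decreases through such an eigenvalue, $m$ changes by at most $\dim\ker F(\lambda)$. It increases by exactly this amount if $\partial_\lambda\mathcal F_\lambda$ is positive definite on the kernel. Lemma 4.3 completes the proof. ∎

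We shall use the semiclassical Weyl law [RS, Section XIII.15]. If $W$ is continuous on $[0,h]$, then the number of negative Dirichlet eigenvalues of $-\hbar^2\partial_Y^2+W$ is

$$\frac1{\pi\hbar}\Big(\int\sqrt{W_-}+o(1)\Big)\qquad\text{as }\hbar\to0 . \tag{4.3}$$

*Proof of Theorem 4.1.* Part (i) is contained in Lemma 4.3. Part (iii) follows from (ii) and Proposition 2.3.

To prove (ii), take $E=\mathcal H_-\cap\mathcal H^\tau$ with $\tau$ small. Below, $C$ is independent of $\tau$ and $\lambda$, and $\|f\|$ is the norm of $L^2(0,h)$.

*Lower bound.* For $f\in H_0^1(0,h)$, consider the roll

$$\mathbf z_f=(0,f,-f'/\ell)\in\mathcal H_+,\qquad\|\mathbf z_f\|^2=\int\big(\ell^{-2}f'^2+\langle|\mathbf r_Y|^2\rangle f^2\big).$$

For $\mathbf e=(u,v,w)\in E$, formula (3.7) gives

$$\mathcal F_\lambda(\lambda\mathbf z_f+\mathbf e)=\lambda^2\|\mathbf z_f\|^2+\int\omega V'f^2+2\int_D\omega fu-\|\mathbf e\|^2+\mathcal K_\lambda(\mathbf e). \tag{4.4}$$

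Write $u=(u+\beta v)-\beta v$. By (2.1) and Lemma 3.1(c),

$$2\int_D\omega fu\le2\Big(\int\omega^2\langle\rho^{-2}\rangle f^2\Big)^{1/2}\|\mathbf e\|+C\tau\|f\|\,\|\mathbf e\| .$$

Also $|\mathcal K_\lambda(\mathbf e)|\le C\tau\|\mathbf e\|^2$. Maximize over $\|\mathbf e\|$ and recall that $S=V'+\omega\langle\rho^{-2}\rangle$. For $\lambda^2\le\tau$ we find

$$\mathcal G_\lambda(\lambda\mathbf z_f)\le\int\big(\lambda^2\ell^{-2}f'^2+(\omega S+C\tau)f^2\big).$$

By (4.3) and Lemma 4.4,

$$\liminf_{\lambda\to0}\lambda N(\lambda)\ge\frac\ell\pi\int\sqrt{(\omega S+C\tau)_-}\,. \tag{4.5}$$

Since $N$ is monotone, restricting to those $\lambda$ that are not eigenvalues makes no difference here or below.

*Upper bound.* Let $\mathbf w\in\mathcal H_+$ and $f=\langle v\rangle/\lambda$. Define

$$\mathbf e_f=\Big(\omega f\rho^{-2},\ -\int_0^Y\omega f\,\partial_X(\rho^{-2})\,dY,\ 0\Big)\in\mathcal H_- .$$

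The map $f\mapsto\mathbf e_f$ is bounded from $L^2(0,h)$ to $\mathcal H_-$, and its second component $v_f$ depends compactly on $f$. Hence, by imposing on $\mathbf w$ finitely many linear conditions that do not depend on $\lambda$, we can ensure that

$$\mathbf w\in\mathcal H^\tau,\qquad f(h)=0,\qquad\mathbf e_f\in E,\qquad\|v_f\|_{L^2(D)}\le\tau\|f\| .$$

By (2.1) and (3.8), we then have

$$\|\mathbf e_f\|^2\le\int\omega^2\langle\rho^{-2}\rangle f^2+C\tau\|f\|^2,\qquad|\mathcal K_\lambda(\mathbf w+\mathbf e_f)|\le C\tau\big(\|\mathbf w\|^2+\|f\|^2\big).$$

The first component of $\mathbf w$ is odd, so it has zero mean. Also

$$\|\mathbf w\|^2\ge\int\langle w\rangle^2=\lambda^2\ell^{-2}\int f'^2 .$$

Therefore (3.7) gives

$$\mathcal G_\lambda(\mathbf w)\ge\mathcal F_\lambda(\mathbf w+\mathbf e_f)\ge\int\big((1-C\tau)\lambda^2\ell^{-2}f'^2+(\omega S-C\tau)f^2\big).$$

The right side is nonnegative when $f$ is orthogonal to the eigenfunctions with negative eigenvalue of the corresponding Dirichlet operator. The conditions imposed earlier define a subspace of $E^\perp$ whose codimension is finite and independent of $\lambda$. So (4.3) and Lemma 4.4 yield

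$$\limsup_{\lambda\to0}\lambda N(\lambda)\le\frac{\ell}{\pi\sqrt{1-C\tau}}\int\sqrt{(\omega S-C\tau)_-}\,. \tag{4.6}$$

Now let $\tau\to0$ in (4.5) and (4.6). Since $S\ge0$, we have $(\omega S)_-=\omega_-S$, and (ii) follows. ∎

The same estimate shows that weak vorticity has a disproportionately strong effect on a Stokes wave.

**Corollary 4.5.** *Consider a sequence of periodic waves, with common $\alpha$ and $h$, for which $\mathbf r$ and $V$ converge in $C^2$ to those of an irrotational periodic wave. Suppose that $\omega=\delta(\omega_*+o(1))$ uniformly, where $\delta\to0+$ and $\omega_*<0$ somewhere. Then, for each $\ell>0$ and each $j$,*

$$\liminf\lambda_j/\sqrt\delta>0 .$$

*Proof.* The spaces $\mathcal H_\pm$ and the seminorm $[\,\cdot\,]$ do not depend on the wave, and the norms are uniformly equivalent. So a single subspace $E$ satisfies (4.2) along the sequence. By (4.2) and (4.4),

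$$\mathcal G_\lambda(\lambda\mathbf z_f)\le\lambda^2\|\mathbf z_f\|^2+\int(\omega V'+C\omega^2)f^2 .$$

Put $\lambda=\Lambda\sqrt\delta$ and divide by $\delta$. The right side tends to $\Lambda^2\|\mathbf z_f\|^2+\int\omega_*V'f^2$, evaluated at the limiting wave. For that wave, $V'=S>0$ on $(0,h]$.

Choose a space of dimension $j+d$ of functions $f$ supported in $\{\omega_*<0\}$. For small $\Lambda>0$, the limiting form is negative definite on this space. The assertion follows from Lemma 4.4. ∎

## 5. Growth rates of small-amplitude waves

### 5.1. The limiting problem

Let $U$ be smooth on $[0,h]$. We consider waves of amplitude $\varepsilon\to0+$ on the current $\delta U$, where $\delta=\delta(\varepsilon)>0$ tends to a limit $\delta_0\in[0,\infty)$. Both a fixed current and an arbitrarily weak one are allowed.

Precisely, we assume that $V\to V_0=\delta_0U-c<0$ in $C^1$, that $\omega=-\delta(U'+o(1))$ uniformly, and that

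$$\mathbf r=(X,Y)+\varepsilon\big(-\alpha^{-1}\Phi'\sin\alpha X,\ \Phi\cos\alpha X\big)+o(\varepsilon)\qquad\text{in }C^2. \tag{5.1}$$

Here $\Phi$ solves the bifurcation equation

$$(V_0^2\Phi')'=\alpha^2V_0^2\Phi,\qquad\Phi(0)=0,\qquad\Phi(h)=1,\qquad V_0(h)^2\Phi'(h)=g. \tag{5.2}$$

The waves obtained by local bifurcation from $\delta U$ have this form ([CS1], [HL, Section 2], with $\delta$ as an additional parameter). Indeed, their streamlines are $y=Y+\varepsilon\Phi(Y)\cos\alpha x+o(\varepsilon)$, and the first component in (5.1) follows from area preservation.

Their mean depth is in general $h+o(1)$. A dilation of $Y$ and $v$ in formula (5.9) below removes the difference, and only multiplies each coefficient there by $1+o(1)$. We therefore take the mean depth to be $h$.

From (5.1) and Lemma 2.2,

$$S=\varepsilon^2(S_0+o(1)),\qquad S_0=-\alpha^2V_0\,(\Phi^2)' . \tag{5.3}$$

By (5.2), $S_0>0$ on $(0,h]$.

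We call $\ell$ *resonant* if the parallel flow carries a steady oblique wave with wave vector $(n\alpha,\ell)$ for some $n\ge1$. This means that, with $\kappa_n^2=n^2\alpha^2+\ell^2$, the problem

$$(V_0^2B')'=\kappa_n^2V_0^2B,\qquad B(0)=0,\qquad n^2\alpha^2V_0(h)^2B'(h)=g\kappa_n^2B(h) \tag{5.4}$$

has a nonzero solution.

Only a discrete set of $\ell$ is resonant. To see this, let $I(\kappa)$ be the minimum of $\int V_0^2(B'^2+\kappa^2B^2)$ over $B(0)=0$, $B(h)=1$. Resonance means that $\kappa_n^2/I(\kappa_n)=n^2\alpha^2/g$. The function $\kappa^2/I(\kappa)$ is strictly increasing, and is comparable to $\kappa$ for large $\kappa$. So each $n$ gives at most one resonant $\ell$, and these values tend to infinity.

For nonresonant $\ell$, the limiting eigenvalue problem is

$$\Lambda^2(f''-\ell^2f)+\ell^2U'S_0f=\delta_0\,\alpha^2\ell^2U'\,(\Phi'Z+V_0\Phi B),\qquad f(0)=f(h)=0, \tag{5.5}$$

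where $B$ and $Z$ are determined from $f$ by

$$\begin{aligned}
&V_0B'=\kappa_1^2Z+2U'\Phi'f,\qquad(V_0Z)'=V_0^2B-2V_0U'\Phi f,\\
&B(0)=0,\qquad\alpha^2V_0(h)Z(h)=gB(h).
\end{aligned} \tag{5.6}$$

When $\delta_0=0$, the function $S_0$ is the derivative of the classical Stokes drift

$$\frac{c\alpha^2\cosh(2\alpha Y)}{2\sinh^2(\alpha h)},$$

and (5.5) is the equation of Craik [C1] and Leibovich [Lb]. When $\delta_0>0$, the right side of (5.5) describes the distortion of the wave by the rolls, an effect studied formally in [C2, PW, Ph].

**Theorem 5.1 (Growth rates of small waves).** *Under the assumptions above, let $\ell>0$ be nonresonant. Let $\Lambda_1\ge\Lambda_2\ge\cdots$ be the positive eigenvalues of (5.5)–(5.6). There are infinitely many of them if $U'>0$ somewhere.*

*For each $j$ and all small $\varepsilon$, the wave has a growing mode with real eigenvalue*

$$\lambda=\varepsilon\sqrt\delta\,(\Lambda_j+o(1)).$$

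*Conversely, if eigenvalues $\lambda$ of the waves satisfy $\lambda/(\varepsilon\sqrt\delta)\to\Lambda$ with $\operatorname{Re}\Lambda>0$, then $\Lambda$ is one of the $\Lambda_j$.*

### 5.2. Proof of Theorem 5.1

*Step 1: fields with zero mean displacement.* Let $\mathcal H^\circ=\{\mathbf w\in\mathcal H:\langle v\rangle=0\}$. On this space $b=b^\circ$. As $(\varepsilon,\lambda)\to0$, the form $\mathcal F_\lambda$ converges there in norm to the form $\mathcal F^0$ of the parallel flow $V_0$ at $\lambda=0$.

The form $\mathcal F^0$ couples neither different harmonics in $X$ nor the two parities. On the fields $(u(Y),0,0)$ it equals $-\int u^2$. The $n$-th harmonic in $\mathcal H_-$ can be written as

$$\mathbf e=\big((\xi-V_0'B)\cos n\alpha X,\ -n\alpha V_0B\sin n\alpha X,\ n\alpha\ell^{-1}(\xi+V_0B')\sin n\alpha X\big), \tag{5.7}$$

with $\xi\in L^2$, $B\in H^1$ and $B(0)=0$. Then $b=B\cos n\alpha X$, and

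$$2\mathcal F^0(\mathbf e)=gB(h)^2-\int\big(\xi^2+n^2\alpha^2\ell^{-2}(\xi+V_0B')^2+n^2\alpha^2V_0^2B^2\big). \tag{5.8}$$

The $n$-th harmonic in $\mathcal H_+$ is a translate of (5.7) by a quarter of a wavelength, and on it the form has the opposite sign.

After elimination of $\xi$, the critical points of (5.8) solve (5.4). Since $\ell$ is nonresonant, $\mathcal F^0$ has trivial kernel. It is represented by a compact perturbation of $R$, so it is invertible on $\mathcal H^\circ$.

*Step 2: separation of the rolls.* Put $\mu=\langle\rho^{-2}\rangle$. Each $\mathbf w\in\mathcal H$ can be written uniquely as

$$\mathbf w=\lambda\mathbf z_f+(\omega\mu f,0,0)+\mathbf w^\circ,\qquad f\in H^1(0,h),\quad f(0)=0,\quad\mathbf w^\circ\in\mathcal H^\circ .$$

Formula (3.7) gives the exact identity

$$\begin{aligned}
\mathcal F_\lambda(\mathbf w)={}&\lambda^2(\mathbf z_f,\mathbf z_f)+\int\big(\omega S-\omega^2\mu(\mu\langle\rho^2\rangle-1)\big)f^2+\langle g_e\rangle f(h)^2+\mathcal F_\lambda(\mathbf w^\circ)\\
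&+2\int_D\omega f\big((1-\mu\rho^2)u-\mu\rho^2\beta v\big)+2\lambda(\mathbf z_f,\mathbf w^\circ)+2f(h)\int_\Gamma g_eb,
\end{aligned} \tag{5.9}$$

where $u,v,b$ in the second line belong to $\mathbf w^\circ$. By (5.1),

$$\begin{aligned}
1-\mu\rho^2&=2\varepsilon\Phi'\cos\alpha X+o(\varepsilon),\\
\beta&=-\varepsilon(\alpha^{-1}\Phi''+\alpha\Phi)\sin\alpha X+o(\varepsilon),\\
\mu\langle\rho^2\rangle-1&=\big\langle\rho^{-2}(\rho^2-\langle\rho^2\rangle)^2\big\rangle/\langle\rho^2\rangle=2\varepsilon^2\Phi'^2+o(\varepsilon^2).
\end{aligned}$$

The steady equations give $g_e=g\,y_Y+V^2\mathbf r_{XX}\cdot\mathbf r_Y=g+O(\varepsilon)$. The functions $v,w,b$ belonging to $\mathbf w^\circ$ have zero mean. Hence

$$|(\mathbf z_f,\mathbf w^\circ)|\le C\varepsilon\|f\|_{H^1}\|\mathbf w^\circ\|,\qquad\Big|\int_\Gamma g_eb\,\Big|\le C\varepsilon\|\mathbf w^\circ\| .$$

*Step 3: the limit.* Let $\sigma=\varepsilon\sqrt\delta$, and substitute

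$$\lambda=\sigma\Lambda,\qquad f=f_0+\sigma aY/h,\qquad\mathbf w^\circ=\sigma\mathbf e,$$

with $(f_0,a,\mathbf e)\in H_0^1\times\mathbb C\times\mathcal H^\circ$. By (5.3) and Step 2, $\sigma^{-2}\mathcal F_\lambda$ converges in norm, locally uniformly in $\operatorname{Re}\Lambda>0$, to

$$\Lambda^2\!\int(\ell^{-2}f_0'^2+f_0^2)-\int\big(U'S_0+2\delta_0U'^2\Phi'^2\big)f_0^2+ga^2+2\sqrt{\delta_0}\,\mathcal L(\mathbf e)+\mathcal F^0(\mathbf e),$$

where

$$\mathcal L(\mathbf e)=-\int_DU'f_0\big(2\Phi'u\cos\alpha X+(\alpha^{-1}\Phi''+\alpha\Phi)\,v\sin\alpha X\big).$$

The functional $\mathcal L$ involves only the fields (5.7) with $n=1$. For these, (5.2) gives

$$\mathcal L(\mathbf e)=-\int U'f_0(\Phi'\xi-\alpha^2V_0\Phi B).$$

By Step 1 we may eliminate $\mathbf e$, both for small $\varepsilon$ and in the limit. This produces a holomorphic family of forms $G_\varepsilon(\Lambda)$ on $H_0^1\times\mathbb C$. They are self-adjoint for real $\Lambda$, and their kernels are isomorphic to $\ker F(\sigma\Lambda)$. They converge in norm to

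$$G_0(\Lambda)=\Lambda^2\!\int(\ell^{-2}f_0'^2+f_0^2)-\int U'S_0f_0^2+\delta_0Q(f_0)+ga^2 .$$

Here $2Q(f_0)$ is the stationary value in $(\xi,B)$ of

$$gB(h)^2-\int\big((\xi+2U'\Phi'f_0)^2+\alpha^2\ell^{-2}(\xi+V_0B')^2+\alpha^2V_0^2B^2-4\alpha^2V_0U'\Phi f_0B\big).$$

Elimination of $\xi$ replaces the first two squares in the integral by $\alpha^2\kappa_1^2Z^2$, where $\kappa_1^2Z=V_0B'-2U'\Phi'f_0$. Stationarity in $B$ then gives (5.6), and stationarity of $G_0$ in $f_0$ gives (5.5).

*Step 4: conclusion.* The map $f_0\mapsto(B,Z)$ defined by (5.6) is bounded from $L^2$ to $H^1\times H^1$. So $Q$ is a compact form on $L^2(0,h)$.

Thus (5.5) is the eigenvalue problem, with eigenvalue $\Lambda^2$, of a compact self-adjoint operator on $H_0^1$. If $U'>0$ on an interval, then $\int U'S_0f_0^2-\delta_0Q(f_0)$ is positive definite on subspaces of $H_0^1$ of arbitrarily large dimension. In that case there are infinitely many $\Lambda_j$.

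In the half-plane $\operatorname{Re}\Lambda>0$, the form $G_0(\Lambda)$ is invertible except at the points $\Lambda_j$. Norm convergence therefore proves the converse assertion of the theorem.

For real $\Lambda>0$, the form $G_0(\Lambda)$ is a compact perturbation of a positive definite one. Its Morse index takes different values at $\Lambda_j-\tau$ and $\Lambda_j+\tau$ when $\tau$ is small. For small $\varepsilon$ the same is true of $G_\varepsilon$, which must therefore have a kernel at some real $\Lambda$ between these points. By Proposition 3.2, this kernel yields the required growing mode. ∎
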